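\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BI}{\mathbb I}
\newcommand{\BJ}{\mathbb J}\newcommand{\BO}{\mathbb O}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CD}{\mathcal D}\newcommand{\CE}{\mathcal E}\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}\newcommand{\CO}{\mathcal O}\newcommand{\CZ}{\mathcal Z}
\newcommand{\sL}{\mathscr L}
\newcommand{\fc}{\mathfrak c}\newcommand{\fd}{\mathfrak d}\newcommand{\fD}{\mathfrak D}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\ba}{\mathbf a}\newcommand{\bn}{\mathbf n}\newcommand{\kbar}{\overline k}
\newcommand{\Sht}{\mathrm{Sht}}\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Div}{\mathrm{Div}}\newcommand{\Eis}{\mathrm{Eis}}
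\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\End}{End}
\newcommand{\smat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Taylor expansion in ramified directions]{Shtukas and the Taylor expansion of $L$-functions\\ in ramified directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the intersection number of Heegner--Drinfeld cycles with $r$ legs to the $r$-th tensor power of the divisor group of the base curve. For a cuspidal automorphic representation of $\PGL_2$, we show that these tensors compute
\begin{enumerate}
\item the central values of its quadratic base change $L$-function, twisted by Hecke characters which may be ramified and need not be conjugate self-dual;
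\item the mixed partial derivatives, of every order, of its $p$-adic $L$-function along $\BZ_p$-extensions ramified at ordinary places.
\end{enumerate}
The formula of Yun and Zhang is obtained by taking degrees. The second statement is a higher-derivative analog of Perrin-Riou's $p$-adic Gross--Zagier formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is a higher Gross--Zagier formula in which the $L$-function may be differentiated along any family of id\`ele class characters. Let $F=k(X)$ be a global function field, $F'/F$ a quadratic extension, and $\pi$ a cuspidal automorphic representation of $\PGL_{2,F}$. Yun and Zhang \cite{YZ} expressed the $r$-th central derivative of $L(\pi_{F'},s)$ as an intersection number on a moduli stack of Shtukas with $r$ legs, when $\pi$ and $F'/F$ are unramified. They allowed square-free level and ramified $F'/F$ in \cite{YZ2}, and Bieker \cite{Bi} allowed deeper level at split places. Qiu \cite{Q} treated $r\le1$ with arbitrary ramification. Analogs for $\GL_n\times\GL_{n-1}$ are proved in \cite{LW,Wa}.

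In all of these formulas the variable is $s$. One moves along the characters $|\cdot|^s$, which see only the constant field extension of $F$. However, a function field of characteristic $p$ has infinitely many independent $\BZ_p$-extensions ramified at a single place, and the $p$-adic $L$-function has one variable for each (see \cite{Ta}). We show that Heegner--Drinfeld cycles compute the Taylor expansion in all these variables.

The point is to record where the legs of each intersection point lie. This replaces the intersection number by a zero-cycle on $X^r$. That zero-cycle turns out to lie in $\Div(X)^{\otimes r}$, so it can be paired with $r$ additive id\`ele class characters. Pairing it with $r$ copies of the degree gives back the intersection number. As in \cite{YZ}, the result concerns every Taylor coefficient, whatever the order of vanishing.

\subsection{The data}
Let $k=\mathbb F_q$ have any characteristic $p$. Let $\nu:X'\to X$ be a separable double cover of smooth, proper, geometrically connected curves over $k$, with function fields $F'/F$. We write $\sigma$ for its involution, $\eta$ for its quadratic character and $\fd$ for its discriminant divisor. The symbols $\BA,\BO,\CO_x,\varpi_x,q_x$ have their usual meaning for $F$, and $E_x$ is the multiplicity of a divisor $E$ at $x$. We fix
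\begin{itemize}
\item a finite set $S$ of places containing the support of $\fd$, also viewed as a reduced divisor;
\item an effective divisor $\fn$ on $Y:=X-S$;
\item an effective divisor $N$ whose support is exactly $S$.
\end{itemize}
Put $Y'=\nu^{-1}(Y)$. Let
$$C_N=F^\times\backslash\BA^\times/\{t\in\BO^\times: t\equiv1\bmod N\}$$
be the ray class group. Let $C'_N$ be the ring class group, i.e., the ray class group of $F'$ modulo $\nu^*N$ divided by the image of $\BA^\times$. They are quotients of $\Div(Y)$ and $\Div(Y')$.

Let $G=\PGL_2$, and give $K=K_0(\fn+S)\subset G(\BA)$ volume one. For $L\ge0$ with support $S$, let $w_L$ have components $\smat01{\varpi_v^{L_v}}0$ at $v\in S$ and $1$ elsewhere. On automorphic functions we use the symmetric pairing
$$[\Phi,\Psi]=\int_{G(F)\backslash G(\BA)}\Phi(g)\Psi(gw_S)\,dg.$$

\subsection{$L$-functions and test operators}
Let $\pi$ be a cuspidal automorphic representation of $G(\BA)$ whose conductor is $\fn$ away from $S$ and has exponent at most one at each $v\in S$. Let $\phi\in\pi^K$ be an eigenvector of the operators $U_v$ for $v\in S$, with first Fourier coefficient $1$ (see \S\ref{ss:iso}). The eigenvalues $\alpha_v$ are nonzero. Write $\alpha^E=\prod_{v\in S}\alpha_v^{E_v}$, and let $\widetilde\alpha_v$ be the unramified character of $F_v^\times$ sending $\varpi_v$ to $\alpha_vq_v^{-1/2}$.

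Fix a character $\psi$ of $F\backslash\BA$ attached to a differential whose divisor $\omega$ is disjoint from $\fn+S$. For a Hecke character $\Omega$ of $F'$ unramified outside $S$, let $\pi(\Omega)$ be its automorphic induction, and put $\mu=\eta\cdot(\Omega|_{\BA^\times})^{-1}$. Define
\begin{equation}\label{eq:L}
\sL(\Omega)=\alpha^{\fd}\,\mu(\omega)\,L^S(\pi_{F'}\otimes\Omega,1/2)\prod_{v\in S}\gamma\big(\pi(\Omega)_v\otimes\widetilde\alpha_v,1/2,\psi_v\big)^{-1}.
\end{equation}
Here $L^S$ omits the factors above $S$. The right side means the value at $s=0$ of the rational function of $q^{-s}$ obtained from $\Omega|\cdot|_{F'}^s$. The $\gamma$-factors are the usual interpolation factors of a $p$-adic $L$-function (cf.\ \cite{Di}). For homomorphisms $\chi:C'_N\to\BC^\times$ and $\kappa:C_N\to\BC^\times$, put
$$\sL(\chi,\kappa)=\kappa(\fn)^{-1}\sL\big(\chi\cdot(\kappa\circ\Nm)\big).$$

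A \emph{test operator} is a formal $\BC$-linear combination of symbols $h_DU^M$. Here $D$ is a reduced effective divisor disjoint from $\fn+S$, and $M\ge0$ is supported on $S$. The symbol acts on automorphic functions as $\prod_{x\in D}h_x\prod_{v\in S}U_v^{M_v}$, where $h_x$ is the standard Hecke operator. We say that $f$ \emph{isolates} $\phi$ if
\begin{enumerate}
\item[(a)] $f=(h_{z_1}-h_{z_2})f_1$, where the places $z_1\ne z_2$ have the same class in $C_{\fn+S}$ and do not occur in the test operator $f_1$;
\item[(b)] there is $c_f\neq0$ such that $f\Psi=c_f[\Psi,\phi]\,\phi$ for all cusp forms $\Psi$ of level $K$.
\end{enumerate}
Such operators always exist (Lemma \ref{l:iso}). If $f\phi=\phi$, then $f$ is the projector onto $\phi$ and $c_f=[\phi,\phi]^{-1}$.

\subsection{Heegner--Drinfeld cycles and their intersection}\label{ss:I}
For each $r\geq0$, we define in \S\ref{s:Sht} a morphism of stacks over $Y'^r\otimes\kbar$,
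$$\theta_N:\Sht^r_{T,N}\longrightarrow\Sht^r_G(\fn+S),$$
the \emph{Heegner--Drinfeld cycle of conductor $N$}. The operators $h_D$ and $w_S$ act on the target as correspondences. As for Heegner points, we let $U^M$ act by raising the conductor by $M$. Let $\CZ^r(D,M)$ be the intersection of $w_S\theta_N\times\theta_{N+M}$ with the correspondence $h_D$.

A point $Q$ of $\CZ^r(D,M)$ consists of two rank one Shtukas on $X'$ with the same legs $y_1,\dots,y_r$, and an isogeny between their direct images on $X$. The two Shtukas differ by a class $[Q]\in C'_N$. We call $Q$ \emph{degenerate} if the isogeny is $\CO_{X'}$-linear or $\sigma$-linear. There are no degenerate points if $S\ne\varnothing$, or if $D$ contains more than $r$ inert places. The nondegenerate points are isolated and finite in number (Theorem \ref{th:geom}). With $i(Q)$ the intersection multiplicity, set
\begin{equation}\label{eq:I}
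\BI_{r,N}(\chi,h_DU^M)=\sum_{Q\text{ nondegenerate}}i(Q)\,\chi([Q])\;\nu(y_1)\otimes\cdots\otimes\nu(y_r)\ \in\ \BC\otimes\Div(Y_{\kbar})^{\otimes r},
\end{equation}
and extend linearly to all test operators.

\subsection{Main results: complex version}

\begin{thm}\label{th:main}
Let $f$ isolate $\phi$. Let $\chi$ be a character of $C'_N$, taken to be trivial if $S=\varnothing$. Let $\Lambda\subset\BC$ be the ring generated by the coefficients of $f$ and the values of $\chi$.
\begin{enumerate}
\item There is a unique element $\Theta=\sum_Em_E[E]$ of the group ring $\Lambda[\Div(Y)]$ such that
$$\BI_{r,N}(\chi,f)=\sum_Em_E\,E^{\otimes r}\qquad\text{for all }r\ge0.$$
\item For every homomorphism $\kappa:C_N\to\BC^\times$ we have $\kappa(\Theta)=c_f\,\alpha^{2N}\sL(\chi,\kappa)$.
\end{enumerate}
Consequently, if $\lambda:\Div(Y)\to\BC$ is any homomorphism with $e^\lambda=\kappa$, then
\begin{equation}\label{eq:main}
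\sum_{r\ge0}\frac1{r!}\,\lambda^{\otimes r}\big(\BI_{r,N}(\chi,f)\big)=c_f\,\alpha^{2N}\,\sL(\chi,\kappa).
\end{equation}
\end{thm}
This is proved in \S\ref{ss:pf1}.

\begin{remark}
Take $S=\varnothing$, $\fn=0$ and $\lambda=-s\log q\cdot\deg$. The coefficient of $s^r$ in \eqref{eq:main} is then the main formula of \cite{YZ}; see \S\ref{ss:YZ}. Even in this setting the theorem says more, since it also reaches the twists by all characters of $\Pic(X)$.
\end{remark}

\begin{remark}
By (2), the image of $\Theta$ in $\Lambda[C_N]$ is a modular element in the sense of Mazur and Tate \cite{MT}. By (1), its $r$-th moment in $\Lambda\otimes C_N^{\otimes r}$ is the class of $\BI_{r,N}(\chi,f)$. This identity is integral, and requires no ordinarity. Remark \ref{r:all} extends \eqref{eq:main} to Hecke characters of $F'$ that are not of the form $\chi\cdot(\kappa\circ\Nm)$.
\end{remark}

\subsection{Main results: $p$-adic version}
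Fix an embedding of $\overline\BQ\subset\BC$ into $\overline\BQ_p$. Let $P\subset S$ be a nonempty set of places at which $\alpha_v$ is a $p$-adic unit. Put $N_j=N+jP$, and form the profinite groups
$$\Gamma'=\varprojlim_jC'_{N_j},\qquad\Gamma=\varprojlim_j\widehat C_{N_j}.$$

\begin{thm}\label{th:padic}
There is a bounded measure $\sL_p$ on $\Gamma'\times\Gamma$ whose value on each pair $(\chi,\kappa)$ of characters of finite order is $\sL(\chi,\kappa)$. Let $f$ isolate $\phi$ and have algebraic coefficients. Then, for every finite order character $\chi$ of $\Gamma'$, every $r\ge0$, and all continuous homomorphisms $\lambda_1,\dots,\lambda_r:\Gamma\to\BZ_p$,
$$
\frac{\partial^r}{\partial s_1\cdots\partial s_r}\Big|_{s=0}\sL_p\big(\chi,e^{s_1\lambda_1+\cdots+s_r\lambda_r}\big)
=c_f^{-1}\lim_{j\to\infty}\alpha^{-2N_j}(\lambda_1\otimes\cdots\otimes\lambda_r)\big(\BI_{r,N_j}(\chi,f)\big).
$$
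\end{thm}
This is proved in \S\ref{ss:pf2}. The admissible $\lambda_i$ form a $\BZ_p$-module of infinite rank, in which the degree spans one line. The theorem applies to any non-isotrivial elliptic curve over $F$: one may take for $P$ any finite nonempty set of places of good ordinary or multiplicative reduction, provided $F'/F$ is unramified at the additive places.

\begin{remark}
For $r=1$ the right side is a limit of sums of local intersection numbers weighted by $\lambda_1$, as in the formulas of Perrin-Riou \cite{PR} and Disegni \cite{Di} over number fields. We do not know of an earlier formula of this kind for $r\ge2$.

The results have the following limits. The tensor \eqref{eq:I} is attached to actual cycles. We do not claim that it is invariant under rational equivalence, and we do not compare the limit with a height defined by Galois cohomology. We also exclude places where $\pi$ has conductor exponent at least two and one of $\eta,\chi,\kappa$ is ramified. Finally, the legs avoid $S$; so for $\fd\ne0$ the degree of our tensor involves the modified local factors in \eqref{eq:L}, and not those of \cite{YZ2,Bi}.
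\end{remark}

\subsection{Outline of the proof}
Each side of \eqref{eq:main} is identified with the same finite sum $\BJ$.

On the analytic side (\S\ref{s:RS}), $\BJ$ is a Fourier coefficient of the product of a theta series and an Eisenstein series. This kernel comes from Gross--Zagier \cite{GZ}, and its modification at $S$ comes from Hida \cite{Hi} and Perrin-Riou \cite{PR}.

On the geometric side (\S\ref{s:Sht}--\S\ref{s:int}), we identify the intersection with a scheme of chains of divisors on $X'$. Splitting an isogeny into its linear and $\sigma$-linear parts is the idea of \cite[\S6.1]{YZ}, and the diagonalization in Lemma \ref{l:count} is a pointwise form of \cite[Proposition 8.3]{YZ}. Yun and Zhang evaluate the total intersection number by a Lefschetz trace formula and perverse sheaves. We need the individual multiplicities, and we compute them as lengths. This is possible because reduced divisors $D$ suffice to isolate $\phi$, and for these all the stacks involved are smooth where they meet.

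The two sides are compared in \S\ref{s:pf}.

\part{The analytic side}

\section{A Rankin--Selberg identity}\label{s:RS}

\subsection{Isolating a cusp form}\label{ss:iso}
Write $\ba(t)=\smat t001$, $\bn(z)=\smat1z01$ and $w=\smat01{-1}0$. Additive measures are self-dual, and $\CO_x^\times$ has volume one. We have
$$U_v\Phi(g)=\sum_{z\in\CO_v/\varpi_v}\Phi\big(g\,\bn(z)\ba(\varpi_v)\big),$$
and $h_x$ is given by the same sum at $x$ together with the term $\Phi(g\,\ba(\varpi_x^{-1}))$. These operators commute and are self-adjoint for $[\cdot,\cdot]$. By Harder's theorem, cusp forms of level $K$ have compact support and form a finite-dimensional space. On this space $[\cdot,\cdot]$ is perfect.

Let $\Phi_0$ and $W_\Phi$ denote the constant term and the $\psi$-Whittaker function of $\Phi$. If $\Phi$ is invariant under some group $K_0(\cdot)$, its Fourier coefficients are
$$c(\Phi,E)=q^{\deg E}\,W_\Phi\big(\ba(\varpi^{E-\omega})\big),\qquad E\ge0,$$
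where $\varpi^E$ is an id\`ele with divisor $E$. Our normalization is $c(\phi,0)=1$. The definitions give
\begin{equation}\label{eq:coef}
c(h_DU^M\Phi,0)=c(\Phi,D+M).
\end{equation}

\begin{lem}\label{l:iso}
\begin{enumerate}
\item If $f$ isolates $\phi$, then $f\Phi=c_f[\Phi,\phi]\phi$ for every function $\Phi$ on $G(F)\backslash G(\BA)/K$.
\item Some test operator with algebraic coefficients isolates $\phi$. If $\pi\not\cong\pi\otimes\eta$, we may require every $D$ occurring in it to contain as many inert places as we like.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $g\in G(\BO)$, the function $t\mapsto\Phi_0(\ba(t)g)$ factors through $C_{\fn+S}$, and
$$(h_z\Phi)_0(\ba(t)g)=q_z\Phi_0(\ba(t\varpi_z)g)+\Phi_0(\ba(t\varpi_z^{-1})g).$$
So $f\Phi$ is cuspidal by (a). It is therefore determined by its pairings with cusp forms $\Psi$, which are $[f\Phi,\Psi]=[\Phi,f\Psi]=c_f[\Phi,\phi][\phi,\Psi]$.

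(2) Let $a_z(\pi)$ be the eigenvalue of $h_z$. By Drinfeld's theorem (see \cite{La}), there is an irreducible two-dimensional $\ell$-adic representation $\rho$ of $\pi_1(Y-|\fn|)$ with Frobenius traces $a_z(\pi)$. Its restriction to the closed commutator subgroup is semisimple and nontrivial. So that subgroup contains an element $g$ with $\Tr\rho(g)\ne2$.

Choose a finite quotient of $\pi_1(Y-|\fn|)$ such that $\Tr\rho$ takes disjoint sets of values on the fibers through $g$ and through $1$. We may assume that it surjects onto the quotient of $C_{\fn+S}$ by a class of degree one. Since $g$ lies in the geometric fundamental group, the Chebotarev theorem gives places $z_1,z_2$ of the same degree whose Frobenius classes in this quotient are those of $g$ and $1$. They have the same class in $C_{\fn+S}$, and $a_{z_1}(\pi)\ne a_{z_2}(\pi)$.

Let $\pi'$ run over the other cuspidal representations with $K$-fixed vectors. By strong multiplicity one there are distinct new places $z(\pi')$ at which the eigenvalues of $\pi'$ and $\pi$ differ. If $v\in S$ and $\pi_v$ is unramified, then $U_v$ is a non-scalar operator on the plane of Iwahori-fixed vectors; call its eigenvalues $\alpha_v,\beta_v$. At all other places the fixed vectors form a line. Hence
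$$f=(h_{z_1}-h_{z_2})\prod_{\pi'}\big(h_{z(\pi')}-a_{z(\pi')}(\pi')\big)\prod_{v\in S,\ \pi_v\text{ unramified}}(U_v-\beta_v)$$
maps the cusp forms onto $\BC\phi$. Being self-adjoint, it satisfies (b).

If $\pi\not\cong\pi\otimes\eta$, then $a_z(\pi)\ne0$ for infinitely many inert $z$, and we may multiply $f$ by such $h_z$.
\end{proof}

\subsection{The sum $\BJ$}\label{ss:J}
To the symbol $h_DU^M$ we attach the divisor
$$\Delta=D+M+2N+\fd-S.$$
Let $\Xi(\Delta)$ be the finite set of $\xi\in F-\{0,1\}$ for which
$$a_\xi=\dv(\xi)+\Delta,\qquad b_\xi=\dv(1-\xi)+\Delta-\fn$$
are effective and supported on $Y$. For such $\xi$ and $v\in S$, we have
\begin{equation}\label{eq:cong}
(\xi-1)/\xi\in1+\varpi_v^{\Delta_v}\CO_v,\qquad \Delta_v\ge N_v,\quad\Delta_v>\fd_v.
\end{equation}
Define
$$\BJ(\Omega,h_DU^M)=\sum_{\xi\in\Xi(\Delta)}r_\Omega(a_\xi)\sum_{0\le E\le b_\xi}\mu(E),\qquad r_\Omega(a)=\sum_{\Nm A=a}\Omega(A),$$
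where $A$ runs over effective divisors on $Y'$, and extend linearly.

\begin{thm}\label{th:an}
Let $f$ isolate $\phi$, and let $\Omega$ have conductor dividing $\nu^*N$. If $S=\varnothing$, assume that $\Omega=\kappa\circ\Nm$ with $\kappa$ unramified. Then
$$\BJ(\Omega,f)=c_f\,\alpha^{2N}\sL(\Omega).$$
\end{thm}

The proof takes up \S\ref{ss:forms}--\S\ref{ss:unfold}. After twisting $\Omega$ by $|\cdot|^s_{F'}$, the left side is a Laurent polynomial in $q^{-s}$ and the right side is a rational function. We may therefore replace $\Omega$ by a twist with $\mathrm{Re}(s)\gg0$, so that everything below converges absolutely. Put $L=2N+\fd$.

\subsection{A theta series and an Eisenstein series}\label{ss:forms}
The representation $\pi(\Omega)$ is generic and automorphic, with central character $\mu^{-1}$ \cite[\S12]{JL}. (If $\Omega$ factors through the norm, it is realized by Eisenstein series induced from a twist of $(1,\eta)$.) Choose $\vartheta$ in it with $W_\vartheta=\prod W_{\vartheta,x}$, where $W_{\vartheta,x}$ is spherical for $x\notin S$, and
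\begin{align*}
W_{\vartheta,x}(\ba(\varpi_x^{e-\omega_x}))&=q_x^{-e/2}\,r_\Omega(ex)&&(x\notin S),\\
W_{\vartheta,v}(\ba(t))&=\mu_v(-t)^{-1}\mathbf 1_{\CO_v^\times}(t)&&(v\in S).
\end{align*}
The second choice is possible because the Kirillov model contains $C_c^\infty(F_v^\times)$.

Let $\Eis$ be the Eisenstein series of a section $\varepsilon=\otimes\varepsilon_x$ satisfying
$$\varepsilon\big(\smat{t_1}*0{t_2}g\big)=\mu(t_2)|t_1/t_2|^{1/2}\varepsilon(g),$$
chosen as follows. For $x\notin S$, let $\varepsilon_x^\circ$ be spherical with $\varepsilon_x^\circ(1)=L(\mu_x^{-1},1)$, and put $\varepsilon_x(g)=q_x^{-\fn_x/2}\varepsilon_x^\circ(g\,\ba(\varpi_x^{-\fn_x}))$. For $v\in S$, let $\varepsilon_v$ be supported on the open Bruhat cell, with $\varepsilon_v(w\bn(z))=\mathbf 1_{\CO_v}(z)$. The local Whittaker functions satisfy
$$W_{\Eis,x}(\ba(t))=\mu_x(t)|t|^{1/2}\int_{F_x}\varepsilon_x(w\bn(z))\psi_x(-tz)\,dz,$$
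which gives
\begin{align*}
W_{\Eis,x}(\ba(\varpi_x^{e-\omega_x}))&=\mu(x)^{-\omega_x}q_x^{-e/2}\sum_{j=0}^{e-\fn_x}\mu(x)^j&&(x\notin S),\\
W_{\Eis,v}(\ba(t))&=\mu_v(t)|t|^{1/2}\mathbf 1_{\CO_v}(t)&&(v\in S).
\end{align*}
The product $\Phi=\vartheta\cdot\Eis$ has trivial central character.

\begin{lem}\label{l:local}
Let $v\in S$. For every unramified character $\beta$ of $F_v^\times$, we have, in the sense of rational continuation,
\begin{equation}\label{eq:gamma}
\int_{F_v^\times}W_{\vartheta,v}(\ba(t)w)\beta(t)\,d^\times t=\gamma(\pi(\Omega)_v\otimes\beta,1/2,\psi_v)^{-1}.
\end{equation}
The integrand is supported on $\varpi_v^{-L_v}\CO_v$. Moreover, $\Phi$ is invariant under $K_0(\fn+L)$.
\end{lem}

\begin{proof}
By the local functional equation \cite[Theorem 2.18]{JL}, the integral times the $\gamma$-factor equals
$$\int_{F_v^\times} W_{\vartheta,v}(\ba(t)w^2)(\mu_v\beta^{-1})(t)\,d^\times t=1.$$
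This proves \eqref{eq:gamma}.

Take $\beta=|\cdot|^s$. The $\gamma$-factor is then a constant multiple of $\prod_{v'|v}\gamma(\Omega_{v'},1/2+s,\psi_v\circ\Tr)$ \cite[Theorem 4.7]{JL}. As a Laurent series in $q_v^{-s}$, its inverse has order
$$-\fd_v-\sum_{v'|v}f(v'/v)\max\{\mathrm{cond}(\Omega_{v'}),1\}\ \ge\ -\fd_v-2N_v=-L_v,$$
where $f(v'/v)$ is the residue degree. The element $\ba(t)$, for $t\in\CO_v^\times$, acts on $W_{\vartheta,v}$ by the central character $\mu_v(t)^{-1}$. Hence $t\mapsto W_{\vartheta,v}(\ba(t)w)$ is $\CO_v^\times$-invariant, and the assertion about its support follows.

That assertion says that $W_{\vartheta,v}$ is fixed by the lower unipotent matrices with entry in $\varpi_v^{L_v}\CO_v$. So is $\varepsilon_v$, since $L_v\geq\max\{\mathrm{cond}(\mu_v),1\}$. Both vectors are fixed by $\bn(\CO_v)$, and $\ba(t)$ acts on $\varepsilon_v$ by $\mu_v(t)$ for $t\in\CO_v^\times$. This gives the level of $\Phi$ at $v$. The level outside $S$ is clear.
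\end{proof}

Since $U_v$ lowers the level from $K_0(\varpi_v^l)$ to $K_0(\varpi_v^{l-1})$ for $l\ge2$, the function $\Phi'=U^{L-S}\Phi$ is $K$-invariant. Lemma \ref{l:iso}(1) gives
\begin{equation}\label{eq:two}
c(f\Phi',0)=c_f\,[\Phi',\phi].
\end{equation}
We compute each side.

\subsection{The Fourier coefficient}
By \eqref{eq:coef}, $c(h_DU^M\Phi',0)=c(\Phi,\Delta)$. For $t=\varpi^{\Delta-\omega}$ we have
$$W_\Phi(\ba(t))=\sum_{\xi\ne0,1}W_\vartheta(\ba(\xi t))\,W_\Eis(\ba((1-\xi)t))+\big(\vartheta_0W_\Eis+W_\vartheta\Eis_0\big)(\ba(t)).$$
Only $\xi\in\Xi(\Delta)$ contribute to the sum. For these, the factor at $v\in S$ is $\mu_v((\xi-1)/\xi)$, which is $1$ by \eqref{eq:cong}. So the sum equals $q^{-\deg\Delta}\mu(\omega)^{-1}\BJ(\Omega,h_DU^M)$.

Suppose that $S$ contains a place $v$. Then $W_\vartheta(\ba(t))=0$, since $\Delta_v>0$. Also $\vartheta_0(\ba(t))=0$, since a compactly supported Kirillov function has zero image in the Jacquet module.

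Suppose that $S=\varnothing$. The two constant terms depend only on the class of $D$ in $\Pic(X)$. By the formulas in \S\ref{ss:forms}, the two Whittaker values depend only on the classes of the points of $D$. So the extra terms agree for $D+z_1$ and $D+z_2$, and they cancel in $f$. In both cases,
\begin{equation}\label{eq:left}
c(f\Phi',0)=\mu(\omega)^{-1}\BJ(\Omega,f).
\end{equation}

\subsection{Unfolding}\label{ss:unfold}
We have $\Phi'(g)=\sum_z\Phi(g\,\bn(z)\ba(\varpi^{L-S}))$, with $z$ running over $q^{\deg(L-S)}$ residues. Also $\bn(z)w_S\in w_SK$, and $\ba(\varpi^{S-L})w_S=w_L$ in $G$. Changing variables and then unfolding the Eisenstein series, we get
$$[\Phi',\phi]=q^{\deg(L-S)}\int_{G(F)\backslash G(\BA)}\Phi(g)\phi(gw_L)\,dg=q^{\deg(L-S)}\prod_xZ_x,$$
where
$$Z_x=\int_{\bn(F_x)\backslash G(F_x)}\varepsilon_x(g)\,W_{\vartheta,x}(g)\,W_{\phi,x}(\ba(-1)gw_L)\,dg.$$
Here $W_{\phi,x}(\ba(\varpi_x^{e-\omega_x}))=q_x^{-e}c(\phi,ex)$, and each local component of $K$ has volume one. For $x\notin S$ put $\Sigma_x=\sum_{e\ge0}q_x^{-e}c(\phi,ex)r_\Omega(ex)$.

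\subsubsection*{Places outside $\fn+S$}
The Iwasawa decomposition and $\mathrm{vol}(\CO_x)=q_x^{-\omega_x/2}$ give $Z_x=L(\mu_x^{-1},1)\Sigma_x$. By the unramified Rankin--Selberg identity, this is $L_x(\pi_{F'}\otimes\Omega,1/2)$.

\subsubsection*{Places of $\fn$}
Put $b=\mu(x)^{-1}q_x^{-1}$. If $g\in\GL_2(\CO_x)$ has lower left entry of valuation $j$, then
$$\varepsilon_x(g)=\frac{b^{\max(\fn_x-j,\,0)}}{1-b}=\mathbf 1_{j\ge\fn_x}+\frac{b^{\max(\fn_x-j,\,1)}}{1-b}.$$
The last term has level $K_0(\varpi_x^{\fn_x-1})$. It contributes nothing, because $W_{\vartheta,x}$ is spherical and $\pi_x$ has no vector of that level. Thus $Z_x=\Sigma_x$. Since $c(\phi,ex)=c(\phi,x)^e$, this is again $L_x(\pi_{F'}\otimes\Omega,1/2)$.

\subsubsection*{Places of $S$}
In the coordinates $g=\ba(t)w\bn(z)$, the measure is $q_v|t|^{-1}d^\times t\,dz$, since the Iwahori double coset of $w$ has volume $q_v$. The integrand vanishes for $z\notin\CO_v$ and is constant in $z\in\CO_v$. We also have
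$$ww_L=\ba(-\varpi_v^{L_v})\ \text{ in }G,\qquad W_{\phi,v}(\ba(t))=\widetilde\alpha_v(t)|t|^{1/2}\mathbf 1_{\CO_v}(t).$$
By Lemma \ref{l:local}, including its assertion on the support,
$$Z_v=q_v\,(\alpha_v/q_v)^{L_v}\,\gamma(\pi(\Omega)_v\otimes\widetilde\alpha_v,1/2,\psi_v)^{-1}.$$

Multiplying the local integrals gives $[\Phi',\phi]=\alpha^{2N}\mu(\omega)^{-1}\sL(\Omega)$. With \eqref{eq:two} and \eqref{eq:left}, this proves Theorem \ref{th:an}.\qed

\part{The geometric side}

\section{Shtukas with level structure}\label{s:Sht}

All stacks in this part are over $\kbar$. For a $\kbar$-algebra $R$, put $X_R=X\otimes_kR$. We write ${}^\tau(-)$ for pullback by the $q$-Frobenius of $R$.

\subsection{Bundles and a twisted Frobenius}
Let $\fm=\fn+S+D$, with $D$ reduced and disjoint from $\fn+S$ (possibly zero). Let $\Bun_G(\fm)$ classify, modulo the action of $\Pic_X$, inclusions $\underline\CE=(j:\CE^\flat\hookrightarrow\CE)$ of rank two bundles on $X_R$ whose cokernel is an invertible sheaf on $\fm_R$.

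Let $\mathfrak e\le\fm$ be an effective divisor on $X_{\kbar}$ disjoint from $\fm-\mathfrak e$. The Atkin--Lehner involution $w_{\mathfrak e}$ replaces $\underline\CE$ by $(\CE(-\mathfrak e)\subset\CE^\flat)$ near $\mathfrak e$, and leaves it unchanged elsewhere.

Fix a divisor $\fn'$ on $X'_{\kbar}$ mapping isomorphically onto $\fn_{\kbar}$. Let $\fc'$ be the part of $\fn'$ disjoint from ${}^\tau\fn'$, so that
\begin{equation}\label{eq:c}
{}^\tau\fn'=\fn'-\fc'+\sigma\fc'.
\end{equation}
Put $\fc=\nu(\fc')$, and define an endomorphism of $\Bun_G(\fm)$ by $\tau'(\underline\CE)=w_\fc({}^\tau\underline\CE)$. This twist is the device of supersingular legs from \cite{YZ2}.

\subsection{Shtukas for $G$}
The stack $\Sht^r_G(\fm)$ classifies
\begin{enumerate}
\item points $y_1,\dots,y_r\in Y'(R)$;
\item a chain $\underline\CE_0\to\cdots\to\underline\CE_r$, modulo $\Pic_X$, in which $\CE_{i-1}\to\CE_i$ carries $\CE^\flat_{i-1}$ into $\CE_i^\flat$ and has cokernel invertible on the graph of $\nu(y_i)$;
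\item an isomorphism $\underline\CE_r\cong\tau'(\underline\CE_0)$ in $\Bun_G(\fm)$.
\end{enumerate}
A point of $\Sht^r_G(\fn+S+D)$ is the same as two points of $\Sht_G^r(\fn+S)$ with the same legs, together with an injection of Shtukas between them whose determinant has divisor $D$. This is the correspondence $h_D$.

At a geometric point, let $l^\flat$ and $l$ be the images of $\CE_{i-1}^\flat$ and $\CE_{i-1}$ in the fibers of $\CE_i^\flat$ and $\CE_i$ at $\nu(y_i)$. Call the $i$-th step \emph{singular} if $\nu(y_i)$ is a multiple point of $\fm$, $l^\flat=\ker j$, and $l=\mathrm{im}\,j$.

\begin{lem}\label{l:smooth}
Near a point with no singular step, $\Sht^r_G(\fm)$ is a smooth Deligne--Mumford stack of dimension $2r$.
\end{lem}

\begin{proof}
Given $\underline\CE_i$, the $i$-th step is determined by $(y_i,l^\flat,l)$. The constraints are $j(l^\flat)\subset l$ and the open condition that $\CE_{i-1}^\flat\to\CE_{i-1}$ vanish nowhere. Locally $j=\mathrm{diag}(1,t^m)$ for a coordinate $t$ on $Y$, and $Y'\to Y$ is \'etale. For $l^\flat=[e_1:e_2]$ and $l=[f_1:f_2]$, the first constraint reads
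$$e_1f_2=t(y_i)^me_2f_1.$$
This defines a smooth surface, except where $m\ge2$ and $e_1=f_2=t(y_i)=0$. So, away from singular steps, the map sending a chain to its last term is representable and smooth of relative dimension $2r$.

If $R\to R_0$ is a surjection with square-zero kernel, the Frobenius of $R$ factors through $R_0$. Lifting a Shtuka from $R_0$ to $R$ therefore amounts to lifting its chain with prescribed last term. The lemma follows.
\end{proof}

\subsection{Shtukas for the torus}
Let $\Bun_{T,N}$ classify pairs $(\CL,\ell)$ modulo $\Pic_X$. Here $\CL$ is a line bundle on $X'_R$, and $\ell\subset(\nu_*\CL)|_N$ is a line subbundle generating $(\nu_*\CL)|_N$ over $\CO_{X'}$. This is a smooth commutative group stack defined over $k$, and the isomorphism classes of its $k$-points form $C'_N$. On it we put $\tau'(\CL,\ell)=(({}^\tau\CL)(\fc'),{}^\tau\ell)$.

Let $\Sht^r_{T,N}$ classify points $y_i\in Y'(R)$, a pair $(\CL_0,\ell)$, and an isomorphism $(\CL_r,\ell)\cong\tau'(\CL_0,\ell)$ in $\Bun_{T,N}$, where $\CL_i=\CL_0(y_1+\dots+y_i)$. It is a pullback of the Lang map, hence \'etale over $Y'^r$. Two geometric points with the same legs differ by an element of $C'_N$. Comparing degrees shows that the stack is empty unless $(-1)^r=\eta(\fn)$.

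\subsection{The cycle of conductor $N$}
Define $\Pi_N:\Bun_{T,N}\to\Bun_G(\fn+S)$ by
$$\CE=\text{the preimage of $\ell$ in }\nu_*\CL,\qquad\CE^\flat=\CE\cap\nu_*\CL(-\fn'-\nu^*S).$$
Near $\fc$, by \eqref{eq:c}, ${}^\tau\Pi_N(\CL)$ is the direct image of $({}^\tau\CL(-\sigma\fc')\subset{}^\tau\CL)$. Applying $w_\fc$ and twisting by $\CO(\fc)$ gives that of $({}^\tau\CL\subset{}^\tau\CL(\fc'))$. Thus $\Pi_N$ commutes with $\tau'$. Applied to each $\CL_i$, it defines
$$\theta_N:\Sht^r_{T,N}\longrightarrow\Sht^r_G(\fn+S).$$

No step of such a Shtuka is singular. Indeed, at a point of $\fn$ each fiber is the sum of two lines, indexed by $y_i$ and $\sigma y_i$. Both $l^\flat$ and $l$ are indexed by $\sigma y_i$, whereas $\ker j$ and $\mathrm{im}\,j$ have different indices. (Compare \cite[III, Proposition 3.1]{GZ} and \cite{Bi}.)

Since $S$ and $D$ are reduced, Lemma \ref{l:smooth} applies to the ambient stack and to the correspondence $h_D$ at the images of any point of $\CZ^r(D,M)$. So $\CZ^r(D,M)$ is \'etale locally cut out by $4r$ equations in the smooth $4r$-dimensional stack
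$$\Sht^r_{T,N}\times\Sht^r_G(\fn+S+D)\times\Sht^r_{T,N+M}.$$
At an isolated point these equations form a regular sequence. \emph{Hence the intersection multiplicity at an isolated point of $\CZ^r(D,M)$ is the length of its local ring.}

\section{The intersection as a tensor of divisors}\label{s:int}

We keep the notation $\Delta,\Xi(\Delta),a_\xi,b_\xi$ of \S\ref{ss:J}, and put $N'=N+M$.

\begin{thm}\label{th:geom}
The nondegenerate points form an open and closed substack of $\CZ^r(D,M)$, which is a finite scheme. It is all of $\CZ^r(D,M)$ if $S\ne\varnothing$, or if $D$ contains more than $r$ inert places. For every character $\chi$ of $C'_N$,
\begin{equation}\label{eq:geom}
\BI_{r,N}(\chi,h_DU^M)=\sum_{\xi\in\Xi(\Delta)}\ \sum_{\Nm A=a_\xi}\chi(A)\sum_{0\le E\le b_\xi}\eta(E)\,(b_\xi-2E)^{\otimes r}.
\end{equation}
\end{thm}
The proof is in \S\ref{ss:pfgeom}, after three lemmas.

\subsection{The stack of isogenies}
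Let $\CM$ classify $(\CL,\ell)\in\Bun_{T,N}$ and $(\CL',\ell')\in\Bun_{T,N'}$, together with an injection $w_S\Pi_N(\CL,\ell)\to\Pi_{N'}(\CL',\ell')$ whose determinant has divisor $D$.

Locally $\CO_{X'}=\CO_X[\zeta]$, and $\delta=\zeta-\sigma\zeta$ is an equation for the different $\fD$. After trivializing the line bundles, an $\CO_X$-linear map $u:\nu_*\CL\to\nu_*\CL'$ is uniquely of the form $u(e)=u_+e+u_-\sigma(e)$, where
$$\delta u_+=u(\zeta)-\sigma(\zeta)u(1),\qquad\delta u_-=\zeta u(1)-u(\zeta).$$
We view $u_+$ and $u_-$ as sections of $\CL'\otimes\CL^{-1}(\fD)$ and $\CL'\otimes\sigma^*\CL^{-1}(\fD)$. They satisfy $\det u=\Nm u_+-\Nm u_-$.

\begin{lem}\label{l:M}
The stack $\CM$ classifies triples $(\CL,\CL',u)$, modulo $\Pic_X$, such that
\begin{enumerate}
\item[(i)] $\det u$ has divisor $\Delta-\fd$;
\item[(ii)] $u_+$ is invertible along $\nu^{-1}(S)$;
\item[(iii)] $u_-$ vanishes on $\fn'$.
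\end{enumerate}
For such a triple, $u_-$ is also invertible along $\nu^{-1}(S)$. If $u_+$ defines a relative divisor $A$, then $(\CL',\ell'|_N)\cong(\CL(A),\ell)$ in $\Bun_{T,N}$.
\end{lem}

\begin{proof}
Away from $S$, let $u$ be the given injection. Condition (iii) says that it respects the level structures at $\fn$.

Near $v\in S$, put $n=N_v$ and $n'=N'_v$. Choose bases $e_1,e_2$ of $\nu_*\CL$ and $e_1',e_2'$ of $\nu_*\CL'$, with $e_1$ spanning $\ell$ and $e_1'$ spanning $\ell'$. We are given an isomorphism of pairs
$$\big(\langle\varpi e_1,\varpi^{n+1}e_2\rangle\subset\langle\varpi e_1,\varpi^ne_2\rangle\big)\ \cong\ \big(\langle\varpi e'_1,\varpi^{n'}e'_2\rangle\subset\langle e'_1,\varpi^{n'}e'_2\rangle\big).$$
Let $u$ be its restriction to $\varpi^n\nu_*\CL$. Replace $\CL$ by $\CL(-\nu^*N)$, which does not change the point of $\Bun_{T,N}$. The maps $u$ so obtained are exactly the matrices
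$$\begin{bmatrix}\varpi^n*&\text{unit}\\ \varpi^{n+n'-1}\cdot\text{unit}&\varpi^{n'}*\end{bmatrix}.$$
Equivalently, $u$ vanishes nowhere near $v$, its determinant has divisor $(n+n'-1)v$, and
$$\ell=\ker(u\bmod\varpi^n),\qquad\ell'=\mathrm{im}(u\bmod\varpi^{n'}).$$
A map with the first two properties is locally equivalent to $\mathrm{diag}(1,\varpi^{n+n'-1})$, so it determines two such lines.

It remains to see when these lines generate. Let $\mathrm{pr}(e)=(e-\sigma e)/\delta$ be the coefficient of $\zeta$ in $e$. The pairing $\mathrm{pr}(ee')$ is perfect. Modulo $\varpi^n$ the map $u$ has rank one, so locally
\begin{equation}\label{eq:rank1}
u(e)=c'\,\mathrm{pr}(ce),\qquad\delta u_+=cc',\qquad\delta u_-=-\sigma(c)c'
\end{equation}
for some functions $c,c'$ on $X'_R$. The image generates if and only if $c'$ is a unit. The kernel generates if and only if $c$ is a unit, and it is then spanned by $c^{-1}$. This gives (ii) and the assertion about $u_-$.

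It also shows that $\delta u_+$ carries $\ell$ to $\ell'|_N$. The local elements $\delta$ generate a line bundle on $X$ whose pullback is $\CO(-\fD)$, and the last assertion follows.
\end{proof}

\subsection{The fibers of the invariant}
A point of $\CM(R)$ has the invariant
$$\xi=\Nm(u_+)/\det u\ \in\ H^0(X,\CO(\Delta))\otimes_kR,\qquad\text{with}\quad\xi-1=\Nm(u_-)/\det u.$$
Let $\CM_\xi$ be the fiber over an element $\xi\ne0,1$ of $H^0(X,\CO(\Delta))$. On it, $A=\dv(u_+)$ and $B=\dv(u_-)-\fn'$ are relative effective divisors on $Y'$ with norms $a_\xi$ and $b_\xi$. So $\CM_\xi$ is empty unless $\xi\in\Xi(\Delta)$. Write $\CD_a$ for the finite scheme of effective divisors on $Y'$ with norm $a$.

\begin{lem}\label{l:fiber}
For $\xi\in\Xi(\Delta)$, the map $(A,B):\CM_\xi\to\CD_{a_\xi}\times\CD_{b_\xi}$ is an isomorphism.
\end{lem}

\begin{proof}
Let $\widetilde T=\mathrm{Res}_{X'/X}\Gm$. The smooth group scheme $H=\widetilde T^2/\Gm$ over $X$ acts on $\End(\nu_*\CO)$ by $u\mapsto t'ut^{-1}$. A pair $(\CL,\CL')$ modulo $\Pic_X$ is an $H$-torsor, and $u$ is an equivariant map from this torsor to $\End(\nu_*\CO)$.

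Given $(A,B)$ over $R$, let $\mathcal P$ be the sheaf on $X_R$ of those $u\in\End(\nu_*\CO)$ that satisfy (i)--(iii) and have invariants $(\xi,A,B)$. It suffices to show that $\mathcal P$ is an $H$-torsor. For then $\mathcal P$, with its inclusion, is the only object above $(A,B)$, and it has no nontrivial automorphisms.

Over $Y$, the map $(t',t)\mapsto(t'/t,t'/\sigma t)$ identifies $H$ with the group of pairs in $\widetilde T^2$ with equal norms. The sheaf $\mathcal P$ consists of the pairs $(u_+,u_-)$ with divisors $(A,B+\fn')$ and with $\Nm u_-/\Nm u_+=(\xi-1)/\xi$. It is a torsor under this group, since the norm $\widetilde T\to\Gm$ is smooth and surjective over $Y$.

On a small Zariski neighborhood of $v\in S$, the sheaf $\mathcal P$ is represented by the hypersurface $\det u=\xi^{-1}\Nm u_+$ in the open set where $\delta u_+$ is invertible. Since $\Delta_v>\fd_v$, its fiber at $v$ is given by $\det u=0$. By \eqref{eq:rank1}, this fiber is the scheme of pairs of units $(c,c')$ modulo scaling, which is an $H$-torsor. All fibers of the hypersurface thus have dimension three, so it is flat. A flat scheme with an $H$-action whose fibers are torsors is a torsor.
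\end{proof}

\subsection{Chains of divisors}
Let $b$ be an effective divisor on $Y$. Let $\mathcal S_r(b)$ be the finite scheme of tuples $(B_0,\dots,B_r;y_1,\dots,y_r)$, with $B_i\in\CD_b$ and $y_i\in Y'$, such that
\begin{equation}\label{eq:chain}
B_i+\sigma y_i=B_{i-1}+y_i\quad(1\le i\le r),\qquad B_r={}^\tau B_0.
\end{equation}

\begin{lem}\label{l:count}
The direct image of the cycle $[\mathcal S_r(b)]$ under $(\nu(y_1),\dots,\nu(y_r))$ is
$$\sum_{0\le E\le b}\eta(E)\,(b-2E)^{\otimes r},$$
where $E$ runs over divisors on $Y$.
\end{lem}

\begin{proof}
Fix a closed point, and let $m_{i,y}$ be the multiplicity of $y\in Y'(\kbar)$ in $B_i$. We first show that the length at this point is $\prod_{i=1}^rm_{i,y_i}$.

Let $\mathcal C$ be the scheme of chains of effective divisors of degree $\deg b$ satisfying only the first $r$ equations in \eqref{eq:chain}, with no condition on the norm. All the $B_i$ have the same norm. On the subscheme $B_r={}^\tau B_0$ this norm is $\tau$-invariant, hence locally constant. So $\mathcal S_r(b)$ is open and closed in that subscheme.

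For each place of $b$ choose a uniformizer $t\in F$. It is a coordinate at each geometric point $y$ of $Y'$ above that place. In a deformation, the part of $B_i$ near $y$ is cut out by a monic polynomial
$$P_{i,y}(t)=t^{m_{i,y}}+\sum_{j\geq1}c_{i,y,j}\,t^{m_{i,y}-j}.$$
Put $s_i=t(y_i)$. Since $y_i\neq\sigma y_i$, the $i$-th equation says that $s_i$ is a root of $P_{i,y_i}$, that
$$P_{i-1,y_i}=P_{i,y_i}/(t-s_i),\qquad P_{i-1,\sigma y_i}=(t-s_i)P_{i,\sigma y_i},$$
and that the other polynomials are unchanged. The completed local ring $\widehat\CO$ of $\mathcal C$ is therefore obtained from $\kbar[[c_{r,y,j}]]$ by adjoining the roots $s_r,\dots,s_1$ in turn. It is free of rank $\prod_im_{i,y_i}$ over this ring, with a basis of monomials in the $s_i$.

Give $s_i$ weight $1$ and $c_{r,y,j}$ weight $j$. Then $\widehat\CO$ is the completion of a graded ring, in which every $c_{i,y,j}$ is homogeneous of weight $j$. The condition $B_r={}^\tau B_0$ is the vanishing of the elements
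$$c'_{y,j}=c_{r,{}^\tau y,j}-c_{0,y,j}^{\,q}.$$
Since $qj>j$, the lowest weight part of $c'_{y,j}$ is $c_{r,{}^\tau y,j}$. Passing to associated graded modules, we see that the same monomials form a basis of $\widehat\CO$ over $\kbar[[c'_{y,j}]]$. This gives the asserted length.

Next we add up the lengths. Introduce a variable $e_y$ for each $y\in Y'(\kbar)$. Let $V$ be the $\BQ$-vector space with basis the monomials $e^B=\prod_y e_y^{B_y}$, for $B\in\CD_b(\kbar)$. The Frobenius $\tau$ acts on $V$ by permuting the variables. For $x\in Y(\kbar)$ with preimages $y$ and $\sigma y$, put
$$H_x=e_{\sigma y}\frac{\partial}{\partial e_y}+e_y\frac{\partial}{\partial e_{\sigma y}}.$$
Then $H_xe^B=\sum_{y\mapsto x}B_y\,e^{B-y+\sigma y}$. By the length formula, the total multiplicity above $(x_1,\dots,x_r)$ is therefore $\Tr(\tau H_{x_1}\cdots H_{x_r}\mid V)$.

The $H_x$ have the common eigenbasis
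$$v_E=\prod_x(e_y+e_{\sigma y})^{b_x-E_x}(e_y-e_{\sigma y})^{E_x},\qquad H_xv_E=(b_x-2E_x)v_E.$$
It is indexed by the divisors $0\le E\le b$ on $Y_{\kbar}$; one preimage $y$ is chosen for each $x$. We have $\tau v_E=\pm v_{{}^\tau E}$. If $E$ is defined over $k$, the sign is $\eta(E)$, since each place $x$ contributes $\eta(x)^{E_x}$. The trace is thus $\sum_E\eta(E)\prod_i(b-2E)_{x_i}$, summed over $E$ defined over $k$.
\end{proof}

\subsection{Proof of Theorem \ref{th:geom}}\label{ss:pfgeom}
A point of $\CZ^r(D,M)$ is a chain $(\CL_i,\CL'_i,u_i)$ in $\CM$, where $\CL_i=\CL_{i-1}(y_i)$, $\CL'_i=\CL'_{i-1}(y_i)$, and $u_i$ extends $u_{i-1}$. It comes with an isomorphism from the last term to
$$\big({}^\tau\CL_0(\fc'),{}^\tau\CL'_0(\fc'),{}^\tau u_0\big).$$
The invariant $\xi$ is independent of $i$ and fixed by $\tau$. So $\CZ^r(D,M)$ is a disjoint union of substacks $\CZ_\xi$ indexed by the finite set $H^0(X,\CO(\Delta))$. The degenerate points are those with $\xi\in\{0,1\}$.

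Let $(A_i,B_i)$ be the divisors of $u_i$, when they are defined. The $i$-th step leaves $\CL'\otimes\CL^{-1}$ unchanged and twists $\CL'\otimes\sigma^*\CL^{-1}$ by $y_i-\sigma y_i$. Hence $A_i=A_{i-1}$ and $B_i=B_{i-1}+y_i-\sigma y_i$, and the step exists exactly when this last divisor is effective. By \eqref{eq:c}, the divisors of the twisted Frobenius of the first term are ${}^\tau A_0$ and
$${}^\tau B_0+{}^\tau\fn'+\fc'-\sigma\fc'-\fn'={}^\tau B_0.$$
For $\xi\in\Xi(\Delta)$, Lemma \ref{l:fiber} now gives an isomorphism
\begin{equation}\label{eq:Z}
\CZ_\xi\ \cong\ \{A\in\CD_{a_\xi}:A={}^\tau A\}\times\mathcal S_r(b_\xi).
\end{equation}
The first factor is the reduced finite scheme of effective $k$-rational divisors with norm $a_\xi$. By Lemma \ref{l:M}, the class $[Q]\in C'_N$ of a point is that of $A$. Multiplicities are lengths, so Lemma \ref{l:count} yields \eqref{eq:geom}.

It remains to exclude degenerate points in the two stated cases. If $S\ne\varnothing$, then $u_+$ and $u_-$ are nonzero by Lemma \ref{l:M}. Suppose that $S=\varnothing$ and that $D$ contains more than $r$ inert places. At any geometric point, one such place $x$ carries no leg. If $\xi=1$ (resp.\ $\xi=0$), the part of $A_0$ (resp.\ $B_0$) above $x$ is a $\tau$-invariant divisor with norm $x$. No such divisor exists.\qed

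\part{The comparison}

\section{Proofs of the main results}\label{s:pf}

\subsection{Proof of Theorem \ref{th:main}}\label{ss:pf1}
To the symbol $h_DU^M$ attach
\begin{equation}\label{eq:Theta}
\widetilde\Theta_N(h_DU^M)=\sum_{\xi\in\Xi(\Delta)}\ \sum_{\Nm A=a_\xi}\ \sum_{0\le E\le b_\xi}\eta(E)\,[A,\,b_\xi-2E]\ \in\ \BZ[\Div(Y')\times\Div(Y)],
\end{equation}
and extend linearly. Let $\Theta$ be obtained from $\widetilde\Theta_N(f)$ by applying $\chi$ to the first variable. By Theorem \ref{th:geom}, it satisfies (1).

For any $\Theta$ satisfying (1) and any homomorphism $\lambda:\Div(Y)\to\BC$, the left side of \eqref{eq:main} converges absolutely to $\sum_Em_Ee^{\lambda(E)}$. This proves uniqueness, and shows that \eqref{eq:main} follows from (2).

To prove (2), put $\Omega=\chi\cdot(\kappa\circ\Nm)$, so that $\mu=\eta\kappa^{-2}$. By \eqref{eq:cong}, the divisor $b_\xi+\fn-a_\xi$ of $(\xi-1)/\xi$ is trivial in $C_N$. Hence
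$$\chi(A)\,\eta(E)\,\kappa(b_\xi-2E)=\kappa(\fn)^{-1}\,\Omega(A)\,\mu(E).$$
So $\kappa(\Theta)=\kappa(\fn)^{-1}\BJ(\Omega,f)$, and Theorem \ref{th:an} finishes the proof.\qed

\begin{remark}\label{r:all}
Let $S\neq\varnothing$, and let $\Omega$ be \emph{any} Hecke character of $F'$ with conductor dividing $\nu^*N$. Choose $\lambda:\Div(Y)\to\BC$ with $e^{2\lambda}=\Omega\circ\nu^*$. In \eqref{eq:I}, replace the weight $\chi([Q])$ by $\Omega(A)e^{-\lambda(b_\xi)}$, where $A$ and $\xi$ are attached to $Q$ by \eqref{eq:Z}. By Lemma \ref{l:count}, the series in \eqref{eq:main} then sums to $\BJ(\Omega,f)$, which equals $c_f\alpha^{2N}\sL(\Omega)$.
\end{remark}

\subsection{Proof of Theorem \ref{th:padic}}\label{ss:pf2}
The operator $f$ does not depend on $j$. The constant $c_f$ is algebraic, since $\phi$ takes algebraic values. View
$$\mathbf m_j=c_f^{-1}\alpha^{-2N_j}\widetilde\Theta_{N_j}(f)$$
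as a finite sum of Dirac measures on $\Gamma'\times\Gamma$. The coefficients in \eqref{eq:Theta} are integers, and $\alpha^P$ is a $p$-adic unit. So the $\mathbf m_j$ are uniformly bounded.

By Theorem \ref{th:main}(2), the integral of a finite order character $(\chi,\kappa)$ against $\mathbf m_j$ equals $\sL(\chi,\kappa)$ for all large $j$. Such characters span a dense subspace of the continuous functions. Hence the $\mathbf m_j$ converge weakly to a bounded measure $\sL_p$ with the required values.

The derivative in the theorem is the integral against $\sL_p$ of the continuous function
$$(\gamma',\gamma)\longmapsto\chi(\gamma')\lambda_1(\gamma)\cdots\lambda_r(\gamma).$$
By \eqref{eq:geom}, for large $j$ its integral against $\mathbf m_j$ is $c_f^{-1}\alpha^{-2N_j}(\lambda_1\otimes\cdots\otimes\lambda_r)(\BI_{r,N_j}(\chi,f))$. Letting $j\to\infty$ gives the formula.\qed

\subsection{Taking degrees}\label{ss:YZ}
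Put $\lambda=-s\log q\cdot\deg$ in \eqref{eq:main}. Comparing coefficients of $s^r$ gives
\begin{equation}\label{eq:deg}
\deg\BI_{r,N}(\chi,f)=\frac{c_f\,\alpha^{2N}}{(-\log q)^r}\,\frac{d^r}{ds^r}\Big|_{s=0}\sL(\chi,|\cdot|^s).
\end{equation}

Now assume the hypotheses of \cite{YZ}: $p>2$, $S=\varnothing$, $\fn=0$, and $r$ is even. Scale $f$ so that $f\phi=\phi$. Let $g$ be the genus of $X$. By \cite[Proposition 4.5]{YZ} and its proof, $\eta(\omega)=1$ and $[\phi,\phi]=2q^{2g-2}L(\pi,\mathrm{Ad},1)$. So the right side of \eqref{eq:deg} is
$$\frac{q^{2-2g}}{2(\log q)^r}\,\frac{d^r}{ds^r}\Big|_{s=0}\frac{q^{4(g-1)s}L(\pi_{F'},1/2+s)}{L(\pi,\mathrm{Ad},1)},$$
which is the analytic side of \cite[Theorem 1.2]{YZ}.

The stacks and correspondences of \S\ref{s:Sht} are then those of \cite[\S5]{YZ}, up to applying $\sigma$ to some of the legs. If $\pi\not\cong\pi\otimes\eta$, Lemma \ref{l:iso}(2) lets us choose $f$ with no degenerate points. The left side of \eqref{eq:deg} is then the full intersection number $\BI_r(f)$ of \cite{YZ}. By \cite[Theorem 1.1]{YZ}, this is the self-intersection of the $\pi$-component of the Heegner--Drinfeld cycle, and we recover their formula.

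If $\pi\cong\pi\otimes\eta$, degenerate points do occur, and our argument does not compute their contribution. Comparing \eqref{eq:deg} with \cite[Theorem 1.2]{YZ} shows that it has total degree zero. So in this case too, the degree of our tensor is the intersection number of Yun and Zhang.

\begin{thebibliography}{99}

\bibitem{Bi} P. Bieker, \emph{A higher Gross--Zagier type formula for moduli of shtukas at deeper level}, arXiv:2607.07531.

\bibitem{Di} D. Disegni, \emph{The $p$-adic Gross--Zagier formula on Shimura curves}, Compos. Math. \textbf{153} (2017), 1987--2074.

\bibitem{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986), 225--320.

\bibitem{Hi} H. Hida, \emph{A $p$-adic measure attached to the zeta functions associated with two elliptic modular forms. I}, Invent. Math. \textbf{79} (1985), 159--195.

\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

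\bibitem{La} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002), 1--241.

\bibitem{LW} S. Liu and Z. Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.

\bibitem{MT} B. Mazur and J. Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. \textbf{54} (1987), 711--750.

\bibitem{PR} B. Perrin-Riou, \emph{Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques}, Invent. Math. \textbf{89} (1987), 455--510.

\bibitem{Q} C. Qiu, \emph{The Gross--Zagier--Zhang formula over function fields}, arXiv:1903.02092.

\bibitem{Ta} K.-S. Tan, \emph{$p$-adic $L$-functions for elliptic curves over global function fields}, arXiv:2603.10576.

\bibitem{Wa} Z. Wang, \emph{Special cycle on Shtukas and categorical trace}, arXiv:2509.05526.

\bibitem{YZ} Z. Yun and W. Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions}, Ann. of Math. \textbf{186} (2017), 767--911.

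\bibitem{YZ2} Z. Yun and W. Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions (II)}, Ann. of Math. \textbf{189} (2019), 393--526.

\end{thebibliography}

\end{document}
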